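\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Aut}{Aut}

\begin{document}

\title{Ihara's reciprocity law for Drinfeld modular curves}
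\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Drinfeld modular curves, supersingular points, optimal towers, wild ramification.}
\subjclass[2020]{Primary: 11G09, 11G20; Secondary: 11R58, 14G35, 14H30}

\maketitle

\begin{abstract}
We determine all covers of the Drinfeld modular line over a finite field in which the supersingular points split completely and whose ramification is no worse than that of the modular curves. They are all modular, provided that Drinfeld's level structures at infinity are included, and we compute the Galois group of their compositum. This is the function field analogue of a theorem of Ihara. As a consequence, every asymptotically optimal tower that contains a Drinfeld modular tower, such as the first Garcia--Stichtenoth tower, is itself modular.
\end{abstract}

\section{Introduction}

Let $q$ be a power of a prime $p$, and let $P$ be a monic irreducible polynomial of degree $d$ in $A=\F_q[T]$. Put $Q=q^d$, $\kappa=A/(P)$ and $k=\F_{Q^2}$, and let $\theta$ be the class of $T$ in $\kappa$. The affine line with coordinate $x$ parametrizes the Drinfeld modules
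$$\phi_T=\theta+x\tau+\tau^2,$$
whose $j$-invariant is $x^{q+1}$. Let $S$ be the set of supersingular values of $x$, that is, those for which $\phi_P=\tau^{2d}$. It is contained in $k$ and has $(Q-1)/(q-1)$ elements \cite{gekeler}. Level structures give towers of function fields over $k(x)$ in which $S$ splits completely. These towers are asymptotically optimal: the ratio of the number $N_1$ of rational places to the genus $g$ tends to $Q-1$, the largest value allowed by the Drinfeld--Vl\u{a}du\c{t} bound \cite{dv}.

Much work has gone into making these curves explicit. Schweizer \cite{schweizer} parametrized $X_0(T)$, and Bassa and Beelen \cite{bb} derived from this a closed form for the modular polynomial $\Phi_T(X,Y)$. Elkies \cite{elkiesd} showed that the optimal tower of Garcia and Stichtenoth \cite{gs} is Drinfeld modular, and he asked in \cite{elkies} whether all optimal recursive towers are modular. Behind this lies a basic question: does the splitting of the supersingular points \emph{characterize} the modular curves?

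For elliptic modular curves Ihara \cite{ihara} proved that it does. Over $\F_{p^2}$, a suitable model of $X(N)$ with $p\nmid N$ has no nontrivial unramified cover in which all supersingular points split completely. We know of no earlier analogue for Drinfeld modular curves, where two new difficulties appear. The cusps are wildly ramified, and the Drinfeld half plane has nontrivial finite \'etale covers.

Throughout we put
$$\eps=\frac{2}{q-1}.$$
We call a finite separable extension $E/k(x)$ \emph{admissible} if
\begin{itemize}
\item it is unramified at all finite places,
\item the places in $S$ split completely, and
\item at $x=\infty$, the upper ramification groups of its Galois closure are trivial in all indices $v>1+\eps=(q+1)/(q-1)$.
\end{itemize}
Admissibility passes to subfields, composita and Galois closures. Let $\cF$ be the union of all admissible extensions. Its constant field is $k$.

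The third condition is the natural one. For an extension $E/k(x)$ of degree $n$ with constant field $k$, the Hurwitz formula and the conductor-discriminant formula give
\begin{equation}\label{eq:hurwitz}
\frac{2g(E)-2}{n}=-2+\sum_{\mathfrak p}\deg\mathfrak p\int_{-1}^{\infty}\Big(1-\frac{o_{\mathfrak p}(v)}{n}\Big)\,dv,
\end{equation}
where $o_{\mathfrak p}(v)$ is the number of orbits of the $v$-th upper ramification group at $\mathfrak p$ on the $n$ embeddings of $E$. If $E$ is admissible, the right-hand side is at most $\eps$, and so $N_1(E)\ge n|S|\ge(Q-1)(g(E)-1)$. Thus every tower in $\cF$ is optimal. With any smaller bound on $v$, the Drinfeld--Vl\u{a}du\c{t} bound would leave only finitely many extensions.

In this article we show that $\cF$ is the full modular tower and that
$$\Gal(\cF/k(x))\cong U_1\times\prod_{\fl\ne P}\SL_2(A_\fl)$$
(see Theorem \ref{thm:main}). Here $\fl$ runs over the primes of $A$, and $U_1$ is the group of principal units of norm one in the quaternion division algebra over $\F_q((1/T))$. The factor $U_1$ has no classical counterpart. The theorem contains the literal analogue of Ihara's statement, because an extension of an admissible field is again admissible if it is tame at the cusps, unramified elsewhere and split at the supersingular places. For $P=T$ it takes the form of a non-abelian Kronecker--Weber theorem (see Corollary \ref{cor:kw}). It also implies that an optimal tower containing a modular tower is modular, with no assumption on its ramification, its splitting or its Galois groups (see Corollary \ref{cor:optimal}).

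The overall plan is Ihara's. We lift a cover out of characteristic $P$, use the splitting of $S$ to make the lift invariant under the correspondence $\Phi_P$, and apply the congruence subgroup property. Section \ref{sec:two} constructs the modular tower. In Section \ref{sec:three} we show that a wildly ramified cover can be lifted across the cusp when its ramification is bounded by $1+\eps$. This is the main new step. In Section \ref{sec:four} we classify the $\SL_2(A[1/P])$-equivariant covers of the Drinfeld half plane, using an idea of Scholze and Weinstein. The results are combined in Section \ref{sec:five}.

\section{The modular tower}\label{sec:two}

Put $s=1/x$, and let $k'$ be a finite field. For a finite separable extension $L$ of $k'((s))$, the substitution $x\mapsto x+\delta$ extends uniquely to a Taylor homomorphism $L\to L[[\delta]]$, $f\mapsto f(x+\delta)$, which is the identity modulo $\delta$. The following lemma is a form of a standard description of the last ramification break; compare \cite{deligne84}.

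\begin{lemma}\label{lem:taylor}
Let $L/k'((s))$ be finite Galois with uniformizer $z$, and write $z(x+\delta)=\sum c_j\delta^j$. The upper ramification groups are trivial for all $v>1+\eps$ if and only if this series converges for $|\delta|<|x|^{-\eps}$. In that case $|c_j|\le|z||x|^{j\eps}$ for all $j$.
\end{lemma}
\begin{proof}
Enlarging $k'$, we may assume that the extension is totally ramified, with group $G$. Let $i$ and $\lambda$ be its largest lower and upper breaks, both taken to be $0$ in the tame case. Write $s=h(z)$ with $h$ a power series over $k'$. By Weierstrass preparation, $h(Z)-s$ is a unit times $\prod_{g\in G}(Z-gz)$. For $|\zeta|<|z|^{1+i}$ we therefore have $|h(z+\zeta)-s|=|\zeta|\prod_{g\ne1}|gz-z|$. Moreover
$$1+i+\sum_{j=0}^i(|G_j|-1)=|G|(1+\lambda).$$
Hence $\zeta\mapsto h(z+\zeta)-s$ is an isomorphism from the open disc of radius $|z|^{1+i}$ onto the open disc of radius $|s|^{1+\lambda}$. In the coordinate $\delta$, the second disc is $|\delta|<|x|^{1-\lambda}$, and the inverse map is $z(x+\delta)-z$. If $\lambda\le1+\eps$, this gives the convergence and the bound on $c_j$.

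Suppose that $\lambda>1+\eps$ and that the series converges for $|\delta|<|x|^{-\eps}$. Then $z(x+\delta)-z$ maps the closed disc of radius $|x|^{1-\lambda}$ onto the closed disc of radius $|z|^{1+i}$. So $h(z+\zeta)$ is injective on the latter. This is false, since that disc contains $0$ and some $gz-z\neq 0$.
\end{proof}

For a vector or matrix $y$, let $y^{(q)}$ be obtained by raising all entries to the power $q$.

\begin{lemma}\label{lem:system}
Let $B$ and $C$ be $n\times n$ matrices over a finite extension $k'$ of $k$, with $C$ invertible. The splitting field over $k'(x)$ of
\begin{equation}\label{eq:system}
y^{(q^2)}+xBy^{(q)}+Cy=0
\end{equation}
is unramified at all finite places, and its upper ramification groups at infinity are trivial for $v>1+\eps$.
\end{lemma}
\begin{proof}
The system defines a finite scheme over $k'[x]$ with Jacobian matrix $C$, which proves the first claim. At infinity put $R=|x|^{1/(q-1)}$. Any solution satisfies $\|y\|^q\le R$ in the maximum norm. The series $\eta=y(x+\delta)-y$ is the unique solution without constant term of
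$$\eta=-C^{-1}\big(\delta By^{(q)}+(x+\delta)B\eta^{(q)}+\eta^{(q^2)}\big).$$
Let $c<1$. Among the series converging on $|\delta|\le cR^{-2}$, the right-hand side is a contraction of the ball $\|\eta\|\le cR^{-1}$, because $|x|=R^{q-1}$. Thus $y(x+\delta)$ converges for $|\delta|<R^{-2}=|x|^{-\eps}$. A uniformizer is a polynomial in the coordinates of the solutions with coefficients in $k'((s))$, so Lemma \ref{lem:taylor} applies.
\end{proof}

Let $D=\F_{q^2}((\Pi))$ with $\Pi=\tau^{-1}$, so that $\Pi a=\bar a\Pi$ for $\bar a=a^q$. This is the quaternion division algebra over $F_\infty=\F_q((1/T))$, where $T=\tau^2$. Let $\SL_1(D)$ be its group of elements of reduced norm one, and put $U_i=\SL_1(D)\cap(1+\Pi^i\cO_D)$. The index of $U_1$ in $\SL_1(D)$ is $q+1$. The leading coefficient identifies $U_i/U_{i+1}$ with $\F_{q^2}$ for odd $i$, and with the elements of trace zero for even $i$. We need the following fact; compare \cite{riehm}.

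\begin{lemma}\label{lem:frattini}
The Frattini subgroup of the pro-$p$ group $U_1$ is $U_2$.
\end{lemma}
\begin{proof}
It suffices to generate each $U_i/U_{i+1}$ with $i\ge2$ by products of commutators and $p$-th powers. The commutator of $1+a\Pi+\cdots$ and $1+b\Pi^i+\cdots$ has $\Pi^{i+1}$-coefficient $a\bar b-\bar ab$ for odd $i$, and $-2ab$ for even $i$. This settles all even levels, and all levels if $p$ is odd.

Let $p=2$. Choose $t\in\F_{q^2}[[\Pi^2]]$ of norm one with $t=1+\Pi^2+\cdots$. For $\alpha,\beta\in\F_{q^2}[[\Pi^2]]$ we have $t(\alpha+\beta\Pi)t^{-1}=\alpha+t^2\beta\Pi$. So for odd $i$, the commutator of $t$ with $1+b\Pi^i+\cdots$ is $1+b\Pi^{i+4}+\cdots$. Only level $3$ remains. If $g=1+b\Pi+\cdots\in U_1$ and $b\bar b=1$, the reduced trace of $g$ is $\Pi^2$ modulo $\Pi^4$. By Cayley--Hamilton, $g^2\equiv1+\Pi^2+b\Pi^3\pmod{\Pi^4}$. Products of two such squares give the coefficients $b+b'$ with $b,b'\in\mu_{q+1}$, and these span $\F_{q^2}$.
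\end{proof}

Following Drinfeld \cite{drinfeld2} and Yu (see \cite{zywina}), a level structure at infinity is a series $u=\sum_{i\ge0}u_i\tau^{-i}$ with $\phi_Tu=u\tau^2$. We take $u_0=1$ and $u_{-1}=0$, so that
\begin{equation}\label{eq:u}
u_i^{q^2}+xu_{i-1}^q+\theta u_{i-2}=u_i\qquad(i\ge1).
\end{equation}
Since $D$ is the centralizer of $\tau^2$, the rule $g\mapsto u^{-1}g(u)$ is a homomorphism from the absolute Galois group of $k(x)$ to $1+\Pi\cO_D$. Together with the Tate modules of $\phi$, it gives a homomorphism $\rho_0$ to $(1+\Pi\cO_D)\times\prod_{\fl\ne P}\GL_2(A_\fl)$.

Both kinds of level structure are described by systems \eqref{eq:system}. For $(u_0,\dots,u_n)$, take a nilpotent shift matrix $B$ and $C=\theta B^2-1$. For the $N$-torsion with $P\nmid N$, take $B=1$ and $C=\theta-M$, where $M$ is a companion matrix of $N$. In particular $\rho_0$ is unramified at all finite places.

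At a place in $S$, Frobenius acts on torsion points as $\tau^{2d}=\phi_P$. It sends $u$ to $\tau^{2d}u\tau^{-2d}=uP(\tau^2)\tau^{-2d}$. Its image is therefore the central element $c=(P/T^d,P)$, whichever place in $S$ we take. We define
$$\rho(g)=c^{-\deg g}\rho_0(g),\qquad \cG=U_1\times\prod_{\fl\ne P}\SL_2(A_\fl),$$
where $\deg g\in\widehat{\mathbb Z}$ records the action of $g$ on $\bar k$. By Lemma \ref{lem:system}, $\rho$ factors through $\Gal(\cF/k(x))$.

\begin{proposition}\label{prop:onto}
The image of $\rho$ is $\cG$.
\end{proposition}
\begin{proof}
The reduced norm and the determinants of $\rho$ are characters of bounded conductor that kill the Frobenius of a rational place. By class field theory they have finite order. This order is prime to $p$, because the targets have no $p$-torsion. Since $\A^1_{\bar k}$ has no tame covers, these characters are trivial, and the image lies in $\cG$. We show that $\pi_1(\A^1_{\bar k})$ already maps onto $\cG$.

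The equation $u_1^{q^2}-u_1=-x$ is irreducible, so the projection to $U_1$ is onto by Lemma \ref{lem:frattini}. Let $\cM=[\A^1/\F_{q^2}^\times]$ be the stack of Drinfeld modules of rank two, where $\zeta$ acts by $x\mapsto\zeta^{1-q}x$. For $P\nmid N$, the monodromy of $\cM_{\bar k}$ on the $N$-torsion is the group of matrices in $\GL_2(A/N)$ with determinant in $\F_q^\times$. This follows from the uniformization and the smooth compactification in \cite{drinfeld1}. The monodromy of $\A^1_{\bar k}$ is a normal subgroup of index prime to $p$. It therefore contains $\SL_2(A/N)$, which is generated by elements of order $p$.

If the image were not all of $\cG$, Goursat's lemma would give a character of order $p$ factoring through both $U_1$ and some $\SL_2(A/N)$. By Lemma \ref{lem:frattini} it would define a cover $y^p-y=ax$ with $a\neq0$. On the other hand, the determinant on $\pi_1(\cM_{\bar k})$ factors through a homomorphism $\F_{q^2}^\times\to\F_q^\times$, which kills $\mu_{q+1}$. So the character would extend to $[\A^1/\mu_{q+1}]$, and it would be invariant under $x\mapsto\zeta^2x$ for all $\zeta\in\mu_{q+1}$. The class of $ax$ is not invariant, since $q+1\ge3$.
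\end{proof}

\section{Lifting covers along the Hecke correspondence}\label{sec:three}

Let $\cO=A_P=\kappa[[P]]$, with fraction field $F_P$. We now consider the modules $\phi^x_T=T+x\tau+\tau^2$ over $\cO[x]$. Over $F_P$, the triples $(x,x',f)$, where $f:\phi^x\to\phi^{x'}$ is a monic isogeny with kernel isomorphic to $A/(P)$, form a curve. Its projections $p_1=x$ and $p_2=x'$ are finite \'etale of degree $Q+1$. They are interchanged by passing to the monic isogeny $\hat f$ with $\hat ff=\phi^x_P$.

Let $Y$ be the normalization of $\A^1_\cO$ in this curve. The coefficients of $f$ and $\hat f$ are integral over $\cO[x]$. Comparing coefficients of $\tau^{d+1}$ in $f\phi^x_T=\phi^{x'}_Tf$ gives
\begin{equation}\label{eq:xprime}
x'=x^Q+f_{d-1}-f_{d-1}^{q^2}.
\end{equation}
Hence $p_1,p_2:Y\to\A^1_\cO$ are both finite. They are flat, as $Y$ is a normal surface.

For $P=T$ we have $f=\tau+\beta$ and $\hat f=\tau+\alpha$, and $Y$ is given by
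$$\alpha\beta=T,\qquad x=\alpha+\beta^q,\qquad x'=\beta+\alpha^q.$$
With $z=\beta^{q+1}$, this yields the parametrization $j=(z+T)^{q+1}/z$, $j'=(z+T^q)^{q+1}/z^q$ of $\Phi_T$ used in \cite{schweizer,bb}.

Put $\Lambda=\cO[[s]]$. We give $\Lambda[1/s]\subset F_P((s))$ the $s$-adic absolute value, which is trivial on $F_P$.

\begin{lemma}\label{lem:cusp}
There is a continuous $\cO$-algebra endomorphism $\sigma$ of $\Lambda$, with $\sigma(s)\in s^Q\Lambda^\times$ and $\sigma(s)\equiv s^Q\pmod P$, that has the following properties.
\begin{enumerate}
\item[(a)] The base change of $p_1$ to $\Lambda[1/s]$ is the disjoint union of two copies of $\Spec\Lambda[1/s]$. On them, $(p_1,p_2)$ equals $(\mathrm{id},\sigma)$ and $(\sigma,\mathrm{id})$. In particular $\sigma$ is \'etale on $\Lambda[1/Ps]$.
\item[(b)] Let $m=Q^n$, and let $W$ be the characteristic polynomial of $x$ over $\sigma^n(\Lambda[1/s])$. Then $W(x+\delta)=\delta^m+\sum_{i\ge1}a_i\delta^{m-i}$ with $a_i\in P\Lambda[1/s]$ and $|a_i|\le|x|^{-i\eps}$.
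\end{enumerate}
\end{lemma}
\begin{proof}
Let $\psi$ be the Carlitz module, and let $w$ be the inverse of the usual parameter at the cusp. The Tate--Drinfeld module has $j$-invariant
$$J(w)\in-w^{q-1}\big(1+w^{1-q}A[[w^{1-q}]]\big),$$
and its quotient by the canonical subgroup $\psi[P]$ has $j$-invariant $J(\psi_P(w))$; see \cite{drinfeld1,gekeler}. Put $J(w)=x^{q+1}$, so that $w^{1-q}\in\Lambda$. Define $\sigma(x)\in x^Q(1+s\Lambda)$ by $\sigma(x)^{q+1}=J(\psi_P(w))$. The congruence follows from $\psi_P(w)\equiv w^Q\pmod P$.

The nonzero points of the canonical subgroup of $\phi^x$ have absolute value $|x|^{-1/(q-1)}<1$. By \eqref{eq:xprime}, the monic isogeny $f$ with this kernel has $x'=\sigma(x)$. Since $\phi^x$ has no extra endomorphisms, $f$ is determined by $x$ and $x'$, so it is defined over the fraction field of $\Lambda$. This point of $Y$ and its dual give components of the base change of degrees $1$ and $Q$. The base change is normal of degree $Q+1$, which proves (a).

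For (b), note that $W(x+\delta)\equiv\delta^m\pmod P$. It remains to show that every root $x_1$ of $W$ satisfies $|x_1-x|\le|x|^{-\eps}$. The series $\sigma^n(x)$ takes the same value at $x_1$ and at $x$, whence $|x_1/x-1|<1$. Choose $w_1$ with $J(w_1)=x_1^{q+1}$ and $|w_1/w-1|<1$. Then $\psi_{P^n}(w_1)=\psi_{P^n}(w)$. So $w_1-w$ is algebraic over $F_P$ and has absolute value at most $1$. Therefore $|x_1/x-1|=|w_1/w-1|\le|w|^{-1}=|x|^{-1-\eps}$.
\end{proof}

The exponents in Lemma \ref{lem:taylor} and Lemma \ref{lem:cusp}(b) cancel exactly. This allows us to lift across the cusp.

Let $K=\kappa((s))$, and let $\cE=K[[P]]$ be the $P$-adic completion of $\Lambda[1/s]$. For a finite separable extension $L/K$, the ring $\cE_L=L[[P]]$ is finite \'etale over $\cE$. Hence $\sigma$ extends uniquely to an endomorphism of $\cE_L$ lifting the $Q$-th power map of $L$.

\begin{proposition}\label{prop:local}
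Let $L/k((s))$ be finite Galois, with trivial upper ramification groups for $v>1+\eps$. Then there is a $\Lambda$-subalgebra $\cL\subset\cE_L$, finite and free over $\Lambda$, such that
\begin{enumerate}
\item[(a)] reduction modulo $P$ gives $\cL/P\cL\cong\cO_L$,
\item[(b)] $\sigma(\cL)\subset\cL$,
\item[(c)] $\cL[1/s]$ is \'etale over $\Lambda[1/s]$.
\end{enumerate}
It is compatible with $K$-isomorphisms of $L$.
\end{proposition}
\begin{proof}
Put $\cL_0=\cO_L[[P]]$ and $\cL_n=\{f\in\cE_L:\sigma^nf\in\cL_0\}$. We will obtain $\cL$ as the limit of the rings $\cL_n$.

The ring $\cE_L$ is free of rank $Q$ over $\sigma\cE_L$. As in \cite{coleman}, let $\cN$ be the norm to $\sigma\cE_L$ followed by $\sigma^{-1}$. Then $\cN f\equiv f\pmod P$. The trace vanishes modulo $P$, so $\cN(1+P^i\cE_L)\subset1+P^{i+1}\cE_L$ for $i\ge1$. Let $z$ be a uniformizer of $L$ and put $z_n=\cN^nz$. It follows that $z_{n+1}\equiv z_n\pmod{P^{n+1}}$.

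We claim that $z_n\in\cL_n$. Let $m$ and $W$ be as in Lemma \ref{lem:cusp}. As $L=L^m[x]$, we have
$$\cE_L\otimes_{\sigma^n\cE_L}\cE_L=\cE_L[\delta]/(W(x+\delta)),\qquad\delta=1\otimes x-x\otimes1.$$
In this ring $\delta^m$ is divisible by $P$, and $1\otimes z=\sum c_j\delta^j$. Indeed, modulo any power of $P$, the homomorphisms $f\mapsto1\otimes f$ and $f\mapsto f(x+\delta)$ on $L$ agree modulo a nilpotent ideal. They therefore agree on $L^{p^r}$ for large $r$. They also agree on $x$, and so on $L$.

Thus $\sigma^nz_n$ is the determinant of multiplication by $\sum c_j\delta^j$. On $\cL_0[1/s]$ use the absolute value $|\sum f_iP^i|=\max|f_i|$, and give the basis vector $\delta^i$ the length $|x|^{-i\eps}$. By Lemma \ref{lem:cusp}(b), multiplication by $\delta$ has norm at most $|x|^{-\eps}$. By Lemma \ref{lem:taylor}, multiplication by each $c_j\delta^j$ has norm at most $|z|$. This bound is preserved under $P$-adic limits, so $|\sigma^nz_n|\le|z|^m$. This proves the claim.

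Let $(b_i)$ be a $\kappa$-basis of the residue field of $L$, and let $e$ be the ramification index. The ring $\cL_n$ contains $\Lambda$, the $b_i$ and $z_n$. Its reduction modulo $P$ lies in $\cO_L$, and $Pf\in\cL_n$ implies $f\in\cL_n$. By successive approximation, the elements $b_iz_n^j$ with $0\le j<e$ form a $\Lambda$-basis of $\cL_n$. In particular $\cL_n/P\cL_n=\cO_L$, so $\cL_n$ is regular.

By Lemma \ref{lem:cusp}(a), $\cL_0$ is \'etale over $\sigma^n\Lambda$ after inverting $Ps$. The same then holds for the intermediate normal ring $\sigma^n\cL_n$. So the discriminant of $\cL_n$ over $\Lambda$ is a unit times $P^as^b$. Reduction modulo $P$ shows that $a=0$ and that $b$ is the discriminant exponent of $L/K$.

Let $z_\infty=\lim z_n$, and let $\cL$ be the $\Lambda$-span of the $b_iz_\infty^j$ with $0\le j<e$. Then
$$\cL=\bigcap_n(\cL_n+P^n\cE_L).$$
Hence $\cL$ is a ring, does not depend on any choices, and satisfies (a). Property (b) follows from $\sigma\cL_{n+1}\subset\cL_n$. The discriminant of $\cL$ is a $P$-adic limit of elements of $s^b\Lambda^\times$, which gives (c).
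\end{proof}

We now use the splitting of $S$, as in \cite{ihara}. Let $\mathbb C_\infty$ be the completion of an algebraic closure of $F_\infty$. Fix an embedding of abstract fields $F_P\to\mathbb C_\infty$ over $\F_q(T)$. One exists because $\mathbb C_\infty$ is algebraically closed and both fields have the cardinality of the continuum.

\begin{proposition}\label{prop:global}
Let $E/k(x)$ be admissible and Galois with group $G$. Then there are connected \'etale $G$-torsors $\cX_1$ and $\cX_2$ over $\A^1_{\mathbb C_\infty}$, and a $G$-equivariant isomorphism $p_1^*\cX_1\cong p_2^*\cX_2$ over $Y_{\mathbb C_\infty}$.
\end{proposition}
\begin{proof}
Let $X=\Spec R$ be the normalization of $\A^1_k$ in $E$, viewed as a finite \'etale cover of $\A^1_\kappa$. Then $R\otimes_{\kappa[x]}K$ is a product of fields $L$ as in Proposition \ref{prop:local}. Modulo each power of $P$, glue $R[[P]]$ to the product of the rings $\cL$. By Grothendieck's existence theorem we obtain a finite flat cover $\bar\cX\to\PP^1_\cO$ with an action of $G$. It is proper and smooth over $\cO$, since its special fibre is smooth.

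Every point of the branch locus specializes to the point $\infty$ of the special fibre. By Proposition \ref{prop:local}(c), the branch locus is therefore contained in $s=0$. So the part $\cX$ lying over $\A^1_\cO$ is finite \'etale. Its base change to $\mathbb C_\infty$ is a disjoint union of two connected $G$-torsors $\cX_1$ and $\cX_2$, one for each $\kappa$-embedding of $k$.

At a point of the special fibre $Y_\kappa$, the product $\hat ff=\phi_P$ is inseparable. In characteristic $P$, the inseparable degree of an isogeny is a power of $Q$. Hence $Y_\kappa$ is the union of the closed sets $Y_1=\{f=\tau^d\}$ and $Y_2=\{\hat f=\tau^d\}$, and they meet only above $S$. On $Y_1$ we have $x'=x^Q$, and the $Q$-th power map $\mathrm{Fr}$ of $X$ gives an isomorphism $p_1^*X\to p_2^*X$. On $Y_2$ we have $x=x'^Q$, and we use the inverse of the isomorphism $p_2^*X\to p_1^*X$ given by $\mathrm{Fr}$. The two isomorphisms agree on $Y_1\cap Y_2$, because $\mathrm{Fr}^2$ fixes every geometric point of $X$ above $S$. As the covers are \'etale, the isomorphisms glue over $Y_\kappa$. The result lifts uniquely to an isomorphism $\iota$ between $p_1^*\cX$ and $p_2^*\cX$ over the $P$-adic completion of $Y$. It commutes with $G$ and acts on $k$ by the nontrivial automorphism over $\kappa$.

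It remains to show that $\iota$ is algebraic. It lies in the $P$-adic completion of
$$H=\mathrm{Hom}_{\cO_Y}(p_2^*\cO_\cX,p_1^*\cO_\cX),$$
which is a finite projective $\cO[x]$-module through $p_1$. Inside $\cE$ we have $\kappa[x][[P]]\cap\Lambda[1/s]=\cO[x]$. So it suffices to show that the image of $\iota$ in $H\otimes\cE$ lies in $H\otimes\Lambda[1/s]$.

By the uniqueness of lifts, on the two components in Lemma \ref{lem:cusp}(a) the map $\iota$ is given by the linearization of $\sigma:\cE_L\to\cE_L$ and by its inverse. By Proposition \ref{prop:local}(b), this linearization comes from a map
$$\cL[1/s]\otimes_{\Lambda[1/s],\sigma}\Lambda[1/s]\longrightarrow\cL[1/s].$$
This is a map of finite \'etale algebras over a domain, and it becomes an isomorphism over $\cE$. So it is an isomorphism. Thus $\iota$ is algebraic, and the same argument applies to $\iota^{-1}$. We finish by base change to $\mathbb C_\infty$.
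\end{proof}

\section{Equivariant covers of the Drinfeld half plane}\label{sec:four}

Let $\Omega=\PP^1(\mathbb C_\infty)\setminus\PP^1(F_\infty)$, viewed as a rigid analytic space, and let $\Gamma=\SL_2(A[1/P])$. The group $\Gamma$ is dense in $\SL_2(F_\infty)$ and finitely generated \cite{omeara}. By Serre's theorem \cite{serre}, every subgroup of finite index is a congruence subgroup, so that
$$\widehat\Gamma=\prod_{\fl\ne P}\SL_2(A_\fl).$$

We also use the following results of Moore \cite{moore}. For a place $v$ of $\F_q(T)$ with completion $F_v$ and residue field $\kappa_v$, the topological central extensions of $\SL_2(F_v)$ by a finite abelian group $M$ are classified by the homomorphisms $\kappa_v^\times\to M$. They split continuously over the maximal compact subgroups. Given $\chi:\F_q^\times\to M$, the sum over all $v$ of the extensions attached to $\chi\circ N_{\kappa_v/\F_q}$ splits over $\SL_2(\F_q(T))$.

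The next lemma is in the spirit of \cite{deligne78}.

\begin{lemma}\label{lem:meta}
Suppose that a topological central extension of $\SL_2(F_\infty)$ by a finite group $M$ splits over a subgroup of finite index in $\Gamma$. Then it splits continuously.
\end{lemma}
\begin{proof}
Let the extension correspond to $\chi:\F_q^\times\to M$. We must show that $\chi=1$. For this we may divide $M$ by its $p$-part.

By the congruence subgroup property, the restriction of the extension to $\Gamma$ is inflated from some $\SL_2(A/N)$. This group is an extension of a product of groups $\SL_2(\kappa_v)$ by a $p$-group. Each $\SL_2(\kappa_v)$ is generated by elements of order $p$, and its Sylow subgroups at the other primes are cyclic or generalized quaternion. So its abelianization and its Schur multiplier are $p$-groups. It follows that $H^2(\SL_2(A/N),M)=0$, and the extension splits over $\Gamma$.

By Moore's results, the extension of $\SL_2(F_P)$ attached to $\chi\circ N_{\kappa/\F_q}$ also splits over $\Gamma$. Write $\SL_2(F_P)=C_1*_{C_1\cap C_2}C_2$, where $C_1=\SL_2(\cO)$ and $C_2$ is its conjugate by $\mathrm{diag}(1,P)$; see \cite[II.1.4]{trees}. Each $\Gamma\cap C_i\cong\SL_2(A)$ is generated by elements of order $p$, so the splitting over it is unique. The continuous splittings over $C_1$ and $C_2$ therefore agree on the dense subgroup $\Gamma\cap C_1\cap C_2$ of $C_1\cap C_2$. Hence they define a continuous splitting over $\SL_2(F_P)$. The norm is surjective, so $\chi=1$.
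\end{proof}

Finally we need the duality between the Drinfeld and Lubin--Tate towers, due to Faltings and, in equal characteristic, to Genestier and Lafforgue \cite{fgl}. We use it in the following form. There is a diamond $\mathcal T$ over $\mathbb C_\infty$, with commuting actions of $\SL_2(F_\infty)$ and $\SL_1(D)$, and there are equivariant maps
\begin{equation}\label{eq:twin}
\Omega\longleftarrow\mathcal T\longrightarrow\PP^1.
\end{equation}
The left map is a pro-\'etale $\SL_1(D)$-torsor, and the right map is a pro-\'etale $\SL_2(F_\infty)$-torsor. Explicitly, $\mathcal T$ classifies the maps $\cO^2\to\cO(1/2)$ on the Fargues--Fontaine curve of $F_\infty$ whose determinant is a fixed nonzero section of $\cO(1)$ vanishing at the point given by $F_\infty\subset\mathbb C_\infty$. The torsor properties then follow, in any characteristic, from \cite[Theorems II.2.14 and II.2.19]{fs}. The use of \eqref{eq:twin} at the end of the next proof follows Scholze and Weinstein \cite[Theorem 7.3.1]{sw}; see also \cite{taylor}.

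\begin{proposition}\label{prop:omega}
The category of $\Gamma$-equivariant finite \'etale covers of $\Omega$ is equivalent to the category of finite sets with a continuous action of $\SL_1(D)\times\widehat\Gamma$. A cover of degree $n$ corresponds to a set with $n$ elements.
\end{proposition}
\begin{proof}
Let $Z\to\Omega$ be such a cover, and put $\Delta=\Aut(Z/\Omega)$. We first construct a continuous action of $\SL_2(F_\infty)$ on $Z$.

Exhaust $\Omega$ by an increasing sequence of connected affinoids $\Omega_n$ that are stable under $\SL_2(\F_q[[1/T]])$. The finite groups $\Aut(Z|_{\Omega_n}/\Omega_n)$ decrease with $n$, so they equal $\Delta$ for large $n$. For a compact open subset $U$ of $\SL_2(F_\infty)$, consider the isomorphisms over $U\times\Omega_n$ between the pullbacks of $Z$ by the projection and by the action. They form a sheaf $\mathcal I_n$ on $\SL_2(F_\infty)$. By Hensel's lemma, its stalk at $g$ is the set of isomorphisms $Z\cong g^*Z$ over $\Omega_n$. In particular the stalks are nonempty on an open subgroup $U_n'$ of $\SL_2(\F_q[[1/T]])$. They are then nonempty on $\Gamma U_n'=\SL_2(F_\infty)$.

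For large $n$, the sheaf $\mathcal I_n$ is thus a $\Delta$-torsor, and the restriction $\mathcal I_{n+1}\to\mathcal I_n$ is an isomorphism. The lifts to $Z$ of the elements of $\SL_2(F_\infty)$ therefore form a topological extension of $\SL_2(F_\infty)$ by $\Delta$, which acts continuously on $Z$. The given action is a section over $\Gamma$.

The centralizer of $\Delta$ in this extension is open and of finite index. It maps onto $\SL_2(F_\infty)$, which has no proper subgroup of finite index. So it is a central extension of $\SL_2(F_\infty)$ that splits over a subgroup of finite index in $\Gamma$. Lemma \ref{lem:meta} gives the desired continuous action.

The group $\SL_2(F_\infty)$ acts trivially on every finite set. So any $\Omega$-morphism between two covers with such actions is equivariant. In particular the action is unique and commutes with $\Delta$. The given action of $\Gamma$ differs from it by a homomorphism $\Gamma\to\Delta$, which extends to $\widehat\Gamma$. Our category is therefore that of finite \'etale covers of $\Omega$ with a continuous $\SL_2(F_\infty)$-action and a commuting continuous action of $\widehat\Gamma$ by deck transformations.

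Finite \'etale covers of a rigid space are the same as those of its diamond, and they satisfy descent along pro-\'etale torsors \cite[Lemma 15.6 and Proposition 9.7]{scholze}. By \eqref{eq:twin}, covers of $\Omega$ with a continuous $\SL_2(F_\infty)$-action correspond to covers of $\PP^1$ with a continuous $\SL_1(D)$-action. As $\PP^1$ is simply connected, these are the finite continuous $\SL_1(D)$-sets.
\end{proof}

\section{The reciprocity law}\label{sec:five}

We can now determine the field $\cF$.

\begin{theorem}\label{thm:main}
For every prime power $q$ and every monic irreducible $P\in\F_q[T]$, the map $\rho$ is an isomorphism
$$\Gal(\cF/k(x))\longrightarrow U_1\times\prod_{\fl\ne P}\SL_2(A_\fl).$$
In particular, $\bar k\cF$ is generated over $\bar k(x)$ by the torsion points of $\phi$ of order prime to $P$ and the elements $u_i$ in \eqref{eq:u}.
\end{theorem}
\begin{proof}
Let $G$ be a finite quotient of $\Gal(\cF/k(x))$. We first show that $G$ is a quotient of $\cG$.

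Put $\Gamma_1=\GL_2(A)$, let $\Gamma_2$ be its conjugate by $\mathrm{diag}(1,P)$, and let $\Gamma_0=\Gamma_1\cap\Gamma_2$. Over $\mathbb C_\infty$, the stack $\cM$ is uniformized as $[\Gamma_1\backslash\Omega]\cong[\Gamma_2\backslash\Omega]$. The stack of $P$-isogenies is $[\Gamma_0\backslash\Omega]$, and its two maps to $\cM$ come from the inclusions $\Gamma_0\subset\Gamma_i$ \cite{drinfeld1}. The curve $Y_{\mathbb C_\infty}$ is the pullback of the $\F_{q^2}^\times$-torsor $\A^1\to\cM$ along either map. The two actions of $\F_{q^2}^\times$ on it differ by $\zeta\mapsto\zeta^Q$.

Take $\cX_1$ and $\cX_2$ from Proposition \ref{prop:global}, and pull back the covers $\cX_i\to\A^1\to\cM$ to $\Omega$. The isomorphism in that proposition identifies the two pullbacks $\Gamma_0$-equivariantly. We obtain finite \'etale covers $Z\to Z_0\to\Omega$ with an action of the amalgam
$$\Gamma^+=\Gamma_1*_{\Gamma_0}\Gamma_2=\{g\in\GL_2(A[1/P]):\det g\in\F_q^\times\}$$
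(see \cite[II.1.4]{trees}). Here $Z\to Z_0$ is a $G$-torsor, $Z_0\to\Omega$ is an $\F_{q^2}^\times$-torsor, and both structures commute with $\Gamma^+$.

Let $V\to V_0$ be the corresponding map of $\SL_1(D)\times\widehat\Gamma$-sets from Proposition \ref{prop:omega}. Then $|V|=(q^2-1)|G|$. Since $\Gamma_1\backslash Z=\cX_1$ is connected, $\Gamma^+$ permutes the components of $Z$ transitively. As $\Gamma$ is normal of index $q-1$ in $\Gamma^+$, every orbit in $V$ has at least $(q+1)|G|$ elements. The normal subgroup $\cG$ has index $q+1$ in $\SL_1(D)\times\widehat\Gamma$, so its orbits have at least $|G|$ elements.

On the torsor $V_0$, the group $\cG$ acts through a character of order prime to $p$. This character is trivial, because $\cG$ is topologically generated by pro-$p$ subgroups. Hence $\cG$ acts transitively on a fibre of the $G$-torsor $V\to V_0$. This gives a surjection $\cG\to G$.

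By Lemma \ref{lem:frattini} and the finite generation of $\Gamma$, the group $\cG$ is topologically finitely generated. Let $\cG_G$ be its quotient by the intersection of the kernels of all continuous homomorphisms $\cG\to G$. This is a finite group. Let $G'$ be the image of $\Gal(\cF/k(x))$ in $G\times\cG_G$. By the first part of the proof, $G'$ is a quotient of $\cG$. It embeds in a power of $G$, so it is even a quotient of $\cG_G$. But $G'$ maps onto $\cG_G$ by Proposition \ref{prop:onto}. Thus the projection $G'\to\cG_G$ is an isomorphism, and the map $\Gal(\cF/k(x))\to G$ factors through $\rho$. As $G$ was arbitrary, $\rho$ is injective.
\end{proof}

For $P=T$ we have $S=\{0\}$, and the result can be stated without Drinfeld modules.

\begin{corollary}\label{cor:kw}
Consider the maximal extension of $\F_{q^2}(x)$ that is unramified at all finite places, split completely at $x=0$, and has no upper ramification beyond $(q+1)/(q-1)$ at infinity. It is generated by the coordinates of the solutions of the systems
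$$y^{(q^2)}+xBy^{(q)}=y,$$
where $B$ runs over all square matrices over $\F_q$.
\end{corollary}
\begin{proof}
The splitting fields of these systems are admissible, by Lemma \ref{lem:system} and because at $x=0$ all solutions lie in $\F_{q^2}$. Since $\cF$ has constant field $k$, it suffices to show that they generate $\bar k\cF$ over $\bar k(x)$. Nilpotent matrices give the $u_i$.

For $T\nmid N$, let $b$ be the matrix of multiplication by $t$ on $\F_q[t]/(N(t^2))$. Then $b^2$ is conjugate to the sum of two companion matrices of $N$. So the $N$-torsion field is the splitting field of $y^{(q^2)}+xy^{(q)}=b^2y$. By Lang's theorem there is $W\in\bar k[b]^\times$ with $W^{(q)}=bW$. Substituting $Wy$ for $y$ gives the system with $B=b^{-1}$.
\end{proof}

By a tower over $k(x)$ we mean an infinite separable algebraic extension with constant field $k$. The next corollary shows that $\cF$ is a maximal optimal tower, and that it is the only maximal one containing any of its subtowers.

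\begin{corollary}\label{cor:optimal}
Let $E$ be a tower over $k(x)$ that contains a tower $E_0\subset\cF$ over $k(x)$. Then $E$ is asymptotically optimal if and only if $E\subset\cF$.
\end{corollary}
\begin{proof}
We saw in the introduction that towers in $\cF$ are optimal. For the converse, let $\nu$ and $\gamma$ be the limits of $N_1/n$ and $(2g-2)/n$ along a tower, where $n$ is the degree over $k(x)$. Under extension of fields, the contribution of each place of $k(x)$ to $N_1/n$ can only decrease, and each integrand in \eqref{eq:hurwitz} can only increase.

We have $\nu(E_0)\ge|S|$ and $\gamma(E_0)\le\eps$, while $2|S|=(Q-1)\eps$. The Drinfeld--Vl\u{a}du\c{t} bound $2\nu\le(Q-1)\gamma$ forces equality in both. So $\nu(E)\le|S|$ and $\gamma(E)\ge\eps$. If $E$ is optimal, these are equalities too.

Places outside $S$ contribute nothing to $\nu(E_0)$, and hence nothing to $\nu(E)$. So every place in $S$ splits completely in $E$. Similarly, the range $v\le1+\eps$ at infinity contributes $2+\eps$ to \eqref{eq:hurwitz} in the limit along $E_0$, and at least as much along $E$. All other contributions therefore vanish for every finite subextension of $E$. So all of these subextensions are admissible.
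\end{proof}

\begin{remark}
Take $P=T$. By \cite{elkiesd}, the Garcia--Stichtenoth tower
$$x_i^{q-1}x_{i+1}^q+x_{i+1}=x_i^q$$
is a tower in $\cF$ over $k(x)$, where $x=(x_1-x_1^{q^2})/x_1^q$. Hence every optimal tower over $\F_{q^2}$ that contains it is obtained by adding level structures at finite primes and at infinity.
\end{remark}

\begin{remark}
Class field theory gives a check on the abelian part of Theorem \ref{thm:main}. Let $q=3$ and $P=T$, so that $1+\eps=2$. The maximal abelian admissible extension is generated by the covers $y^3-y=ax+bx^2$ with $a,b\in\F_9$, and it has degree $81$. In $\cG$, the quotient $U_1/U_2$ contributes a factor $9$, and the groups $\SL_2(A_{T-1})$ and $\SL_2(A_{T+1})$ contribute a factor $3$ each.
\end{remark}

\begin{remark}
We have treated only the ring $\F_q[T]$. Also, Corollary \ref{cor:optimal} says nothing about optimal towers that share no subtower with a modular one, so it does not decide the general question of Elkies.
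\end{remark}

\end{document}
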